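# $p$-adic automorphic forms determine the local Galois representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be an absolutely irreducible $n$-dimensional $p$-adic Galois representation occurring in the Banach space of $p$-adic automorphic forms on a definite unitary group which is $\mathrm{GL}_n(L)$ at a place above $p$. We prove that the locally analytic vectors of the $\rho$-eigenspace, as a representation of $\mathrm{GL}_n(L)$, determine the restriction of $\rho$ to $\mathrm{Gal}(\overline L/L)$. Nothing is assumed on $n$, $p$, $L$, the reduction of $\rho$ or its $p$-adic Hodge theory. The proof rests on a vanishing theorem and a non-vanishing theorem for Scholze's functor.

## 1. Introduction and notation

Fix a prime $p$ and a CM extension $F/F^+$. Let $G$ be a unitary group over $F^+$, compact at infinity, with $G\times_{F^+}F\cong \mathrm{GL}_n$ and $n\ge 2$. Let $\wp\mid p$ be a place of $F^+$ which splits in $F$, choose $\tilde\wp\mid\wp$, and put $L=F_{\tilde\wp}$. Given a level $U^\wp$ away from $\wp$ and an algebraic weight $W^\wp$ at the other places above $p$, one has the Banach space $\widehat S=\widehat S(U^\wp,W^\wp)$ of $p$-adic automorphic forms over a finite extension $E$ of $\mathbb Q_p$ (§5.1). A continuous representation $\rho:\mathrm{Gal}_F\to \mathrm{GL}_n(E)$ cuts out a Hecke eigenspace
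$$\Pi(\rho):=\widehat S[\mathfrak m_\rho],$$
which is an admissible unitary representation of $\mathrm{GL}_n(L)$.

Breuil and Ding [BD] record two expectations about $\Pi(\rho)$ and its locally analytic vectors $\Pi(\rho)^{\rm an}$. They should determine $\rho_{\tilde\wp}:=\rho|_{\mathrm{Gal}_L}$, and they should depend on nothing else. Their main theorem establishes the first expectation for $\mathrm{GL}_3(\mathbb Q_p)$, when $\rho$ is automorphic and $\rho_{\tilde\wp}$ is semi-stable with $N^2\neq0$ and consecutive Hodge–Tate weights, under conditions on $\overline\rho$. We establish it for every absolutely irreducible $\rho$.

**Theorem 1.1** (Corollary 5.4). *Consider two sets of data as above, with the same $n$ and $L$. Let $\rho$, $\rho'$ be absolutely irreducible representations of the respective Galois groups with $\Pi(\rho)\ne0$ and $\Pi(\rho')\neq 0$. Suppose that for some $a,b\geq1$ there is a $\mathrm{GL}_n(L)$-equivariant topological isomorphism*
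$$(\Pi(\rho)^{\rm an})^{\oplus a}\cong(\Pi(\rho')^{\rm an})^{\oplus b}.$$
*Then $\rho|_{\mathrm{Gal}_L}\cong\rho'|_{\mathrm{Gal}_L}$. In particular the Banach representation $\Pi(\rho)$ determines $\rho_{\tilde\wp}$.*

The conclusion concerns the representations themselves, not their semi-simplifications. For automorphic $\rho$ it says that the Hodge filtration, including all higher $\mathcal L$-invariants, can be recovered from $\Pi(\rho)^{\rm an}$, for any Weil–Deligne type and whether or not $\rho_{\tilde\wp}$ is critical. But $\rho$ need not be automorphic, de Rham or trianguline. We do not address the second expectation.

For $n\geq3$, the earlier characteristic $0$ results known to us concern particular classes of de Rham representations and use explicit subrepresentations of $\Pi(\rho)^{\rm an}$. Besides [BD], see Ding [Di] and Breuil–Ding [BD2] for crystabelline and crystalline representations, and He [He] for semi-stable and potentially crystalline ones. We follow instead Scholze [Sc2], who constructed functors $S^i$ from representations of $\mathrm{GL}_n(L)$ to representations of $D^\times\times\mathrm{Gal}_L$, where $D$ is the central division $L$-algebra of invariant $1/n$. He used them to recover the local Galois representation when $n=2$. For general $n$, Liu [Li] and Liu–Qian [LQ] obtained mod $p$ results in this way, under flatness hypotheses.

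In characteristic $0$ this approach meets two obstacles. The relevant functor $S^{n-1}$ is not left exact, so it need not commute with taking eigenspaces. It could also kill the eigenspace altogether. To deal with both, we define in §2 an explicit two-sided ideal $J$ of $U(\mathfrak{gl}_n)$, and we call a locally analytic representation *degenerate* if each of its vectors is killed by a power of $J$.

**Theorem 1.2** (Theorems 3.3 and 4.4). *Let $\Pi$ be an admissible unitary Banach representation of $\mathrm{GL}_n(L)$.*

1. *For $i<n-1$, the ideal $J$ kills $S^i(\Pi)^{\rm an}$.*
2. *Assume that $\Pi$ is a direct summand of $\mathcal C(K,E)^{\oplus r}$ as a representation of a compact open subgroup $K$. Let $t_1,\dots,t_s$ be commuting endomorphisms of $\Pi$ with nonzero common kernel. Then their common kernel on $S^{n-1}(\Pi)^{\rm an}$ is not degenerate. In particular it is nonzero.*

We outline the argument. Part (1) comes from a Kodaira vanishing theorem on the Gross–Hopkins period space. Our model is Bhatt's theorem for finite covers [Bh], but our local systems have non-compact monodromy, so we give a direct proof. Lan and Pan [LP] had already combined Bhatt's theorem with geometric Sen theory ([Pa], [RC1]) to obtain vanishing results for Shimura varieties.

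If part (2) failed, the Beilinson–Bernstein localization of a generalized eigenspace in $\Pi^{\rm an}$ would be killed, over Drinfeld's space, by a nonzero central element of the enveloping algebra. We propagate this to the whole flag variety one simple root at a time, adapting an idea of Beilinson and Bernstein [BB]. This is a contradiction, because the generalized eigenspace is divisible.

Finally, $S^{n-1}(\widehat S)$ is the completed cohomology of a Shimura variety, and we show that its $\mathfrak m_\rho$-eigenspace has the form $\rho\otimes\tau$. By Theorem 1.2, $S^{n-1}(\Pi(\rho))^{\rm an}$ agrees with $\rho_{\tilde\wp}\otimes\tau^{\rm an}$ modulo degenerate representations, and $\tau^{\rm an}$ is not degenerate. A length count then recovers $\rho_{\tilde\wp}$.

The geometric results that we quote are stated in §3.1 and §5.1. They include results from the preprints [DRC] and [DHKZ].

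**Notation.** We put $d=n-1$ and $C=\mathbb C_p$. Enlarging $E$ is harmless, so we assume that $L\subseteq E\subset C$ and that $E$ splits $D$. All Banach spaces are of countable type. An *ind-Banach complex* is the colimit of a sequence of complexes of Banach spaces. Completed tensor products are formed step by step, and cohomology is that of the underlying complex of vector spaces. An affinoid is *toric* if it has a map to a torus which is a composite of rational embeddings and finite étale maps.

## 2. Degenerate representations

This section contains the algebra and functional analysis that we need.

### 2.1. An ideal of the enveloping algebra

Let $\mathsf U$ be the enveloping algebra of $\mathfrak{gl}_n$ over $\mathbb Q$ and $\mathsf Z$ its centre. Working over $\mathbb Q$ makes $\mathsf Z$ countable. We use three standard facts.

- $\mathsf U$ is free over $\mathsf Z$, and each isotypic component for the adjoint action has finite rank. For any field $\kappa$ over $\mathsf Z$, the graded ring of $\mathsf U\otimes_{\mathsf Z}\kappa$ is the ring of functions on the nilpotent cone, hence a domain [Ko1].
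- $\mathsf U\otimes_{\mathsf Z}\kappa$ has finite length as a bimodule [BG].
- Every nonzero two-sided ideal of $\mathsf U$ contains a nonzero element of $\mathsf Z$ [Dix, 4.2.2]. Hence $\mathsf U\otimes_{\mathsf Z}\mathrm{Frac}(\mathsf Z)$ is central simple.

Let $V$ be the standard representation, with basis $v_1,\dots,v_n$. Let $\Xi\in M_n(\mathsf U)$ be the matrix acting on $N\otimes V$, for any $\mathsf U$-module $N$, by
$$\Xi(s\otimes v_i)=\sum_j e_{ij}s\otimes v_j .$$
It is a root of a monic polynomial of degree $n$ over $\mathsf Z$, its *characteristic polynomial* [Ko2]. Put
$$\Delta=\sum_{w\in S_n}\mathrm{sgn}(w)\,(\Xi^{w(1)-1})_{11}(\Xi^{w(2)-1})_{21}\cdots(\Xi^{w(n)-1})_{n1},\qquad J=\mathsf U\Delta\mathsf U .$$
The symbol of $\Delta$ is $\xi\mapsto\det(v_1,\xi v_1,\dots,\xi^{n-1}v_1)$, which is nonzero on the nilpotent cone. So $J$ has nonzero image in every $\mathsf U\otimes_{\mathsf Z}\kappa$. We fix $0\neq c_0\in J\cap\mathsf Z$.

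**Lemma 2.1.** *Suppose that $\Xi$ satisfies on $N\otimes V$ a monic polynomial of degree $n-1$ with coefficients in $\mathrm{End}_{\mathsf U}(N)$. Then $JN=0$.*

*Proof.* The element $\Delta$ is the determinant, with factors ordered by rows, of the matrix whose columns are the first columns of $1,\Xi,\dots,\Xi^{n-1}$. This determinant is alternating in the columns, and multilinear with respect to operators commuting with $\mathsf U$. On $N$ the last column is a combination of the others. ∎

**Lemma 2.2.** *For every prime $\mathfrak q$ of $\mathsf Z$ there is $0\ne c\in\mathsf Z$ with the following property: in any $\mathsf U_{\mathfrak q}$-module, $c$ kills every vector that is killed by a power of $J$ and a power of $\mathfrak q$.*

*Proof.* Let $R$ be the completion of $\mathsf Z_{\mathfrak q}$, and let $I_k$ be the intersection of the ideals generated by the $J^m$ in $\mathsf U\otimes_{\mathsf Z}R/\mathfrak q^k$. In each isotypic component this decreasing intersection stabilizes. So the maps $I_{k+1}\to I_k$ are surjective, and
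$$I=\{x\in\mathsf U\otimes_{\mathsf Z}R:\ x\bmod\mathfrak q^k\in I_k\text{ for all }k\}$$
is a two-sided ideal surjecting onto $I_1$. We have $I_1\ne0$, since $\mathsf U\otimes_{\mathsf Z}R/\mathfrak q$ is a domain of finite length as a bimodule. Hence some element of $I$ has a unit coordinate in a $\mathsf Z$-basis of $\mathsf U$.

After tensoring with $\mathrm{Frac}(\mathsf Z)$, central simplicity shows that $I$ is generated by an ideal of $R\otimes_{\mathsf Z}\mathrm{Frac}(\mathsf Z)$. That ideal contains the coordinates of all elements of $I$, so it is the unit ideal. Therefore $I$ contains a nonzero $c\in\mathsf Z$, which has the required property. ∎

### 2.2. Admissible representations

Let $H$ be a uniform open subgroup of $\mathrm{GL}_n(L)$ or $D^\times$. Then $\mathrm{Lie}(H)\otimes_LE\cong\mathfrak{gl}_n(E)$ is a direct factor of $\mathrm{Lie}(H)\otimes_{\mathbb Q_p}E$. So $\mathsf U$ acts on every locally analytic representation of $H$, and $\mathsf Z$ acts by endomorphisms. Degenerate representations are stable under subquotients and extensions.

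By [ST], an admissible locally analytic representation $\tau$ is the increasing union of the duals of the modules $M_r(\tau)=D_r(H)\otimes_{D(H)}\tau^*$. These are finitely generated over the noetherian Banach algebras $D_r(H)$, and each functor $M_r$ is exact.

**Lemma 2.3.** *Let $B$ be a noetherian commutative ring acting by endomorphisms on an admissible $\tau$, and let $\mathfrak a\subset B$ be an ideal. The local cohomology $H^j_{\mathfrak a}(\tau)$ vanishes for $j>0$.*

*Proof.* Write $\mathfrak a=(f_1,\dots,f_m)$. For an endomorphism $f$ of a noetherian module $M$, the system of the $M[f^k]$, with transition maps $f$, is pro-zero. By induction on $m$, the Koszul homology $H_j(f_1^k,\dots,f_m^k;M_r(\tau))$ is pro-zero for $j>0$. Dualize and take the colimit over $k$ and $r$. ∎

**Lemma 2.4.** *Let $\tau$ be admissible and not degenerate. There is a function $\ell$ on admissible representations, with values in $\mathbb N\cup\{\infty\}$ and additive in exact sequences, which vanishes on degenerate representations and satisfies $0<\ell(\tau)<\infty$.*

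*Proof.* Let $J'$ be the image of $J$ under the antipode. By Baire's theorem, an admissible $\sigma$ is degenerate if and only if each $M_r(\sigma)$ is killed by a power of $J'$. Choose $r$ for which this fails for $M_r(\tau)$.

In the category of finitely generated $D_r(H)$-modules modulo those killed by a power of $J'$, the object $M_r(\tau)$ is nonzero and noetherian. It therefore has a Krull dimension in the sense of Gabriel and Rentschler, and it has finite nonzero length modulo objects of smaller dimension. Let $\ell(\sigma)$ be the length of $M_r(\sigma)$ in this last quotient category. ∎

### 2.3. Two lemmas on Banach spaces

**Lemma 2.5.** *If an endomorphism $c$ of an ind-Banach complex $N$ kills $H^j(N)$, then it kills $H^j(N\widehat\otimes W)$ for every Banach space $W$.*

*Proof.* Write $N=\varinjlim N_a$, and let $Z_a$ be the space of $j$-cocycles of $N_a$. It is the union over $b\geq a$ of the images of the Banach spaces
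$$\{(z,x)\in Z_a\times N_b^{j-1}: cz=dx\text{ in }N_b^j\}.$$
By Baire's theorem one of them surjects onto $Z_a$. As $W$ has a Banach basis, $\widehat\otimes W$ preserves this surjection and commutes with taking cocycles. ∎

**Lemma 2.6.** *Let $X$ be a toric affinoid over $C$, with perfectoid cover $X_\infty$. Let $\mathrm{Spa}\,A\to X_\infty$ be the limit of a sequence of surjective finite étale maps. Then $\mathcal O(X)\to A$ has a continuous $\mathcal O(X)$-linear retraction.*

*Proof.* For $X_\infty\to X$, discard the monomials with non-integral exponents. By almost purity, a faithfully flat finite étale extension of perfectoid algebras has an element of trace $1$ and norm at most $1+\epsilon$. It thus has a retraction of norm at most $1+\epsilon$. Compose such retractions, with $\prod(1+\epsilon_i)<\infty$. ∎

## 3. Scholze's functor below the middle degree

Here we prove part (1) of Theorem 1.2.

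### 3.1. Notation and preliminaries

Let $\mathcal M$ be the Lubin–Tate space of infinite level over $C$ [SW]. It is a $\mathrm{GL}_n(L)$-torsor over $\mathbb P=\mathbb P^d_C$ and a $D^\times$-torsor over Drinfeld's space $\Omega$. We choose the identifications of the two Lie algebras with $\mathfrak{gl}_n$ so that $\mathbb P$ is the space of lines in $V_C$, and $\Omega$ is the space of lines lying in no $L$-rational hyperplane.

On $\mathbb P$ we have the tautological sequence $0\to\mathcal L\to\mathcal O\otimes V\to\mathcal Q\to0$ and the subbundle $\mathfrak n^0=\mathcal Hom(\mathcal Q,\mathcal L)$ of $\mathcal O\otimes\mathfrak{gl}_n$. We write $\mathfrak u^0$ for the analogous subbundle on $\Omega$.

A representation $\Pi$ of $\mathrm{GL}_n(L)$ descends to a sheaf $\mathcal F_\Pi$ on $\mathbb P$, and $S^i(\Pi):=H^i(\mathbb P,\mathcal F_\Pi)$. We use the following results.

**(L1)** ([Sc2, Thms. 1.1 and 3.2], in the limit.) The $S^i$ form a $\delta$-functor from admissible unitary Banach representations of $\mathrm{GL}_n(L)$ to admissible Banach representations of $D^\times$ with a commuting continuous action of $\mathrm{Gal}_L$. Their integral versions have bounded torsion, and $S^i(\Pi)\widehat\otimes_EC\cong H^i(\mathbb P,\mathcal F_\Pi\widehat\otimes_E\widehat{\mathcal O})$.

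**(L2)** ([DRC, Thm. 1.8].) There is a natural isomorphism $S^i(\Pi)^{\rm an}\cong H^i(\mathbb P,\mathcal F_{\Pi^{\rm an}})$. Thus $S^i(\Pi)^{\rm an}$, with its action of $D^\times\times\mathrm{Gal}_L$, depends only on $\Pi^{\rm an}$.

The space $\mathbb P$ is covered by toric affinoids $X$ over which $\mathcal M$ reduces to an affinoid perfectoid torsor $\widetilde X$ under a compact open subgroup $K\subset\mathrm{GL}_n(L)$, and such that the next two statements hold for $X$ and its rational subsets. We call these affinoids *small*.

**(L3)** ([DRC, Thms. 1.5 and 1.6, Cors. 1.2 and 1.3].) The space $\widehat{\mathcal O}(\widetilde X)$ has the same locally analytic vectors $\mathcal O^{\rm la}(\widetilde X)$ for $K$ and for the stabilizer of $\widetilde X$ in $D^\times$, and it has no higher ones. They are killed by $\mathfrak n^0$ and $\mathfrak u^0$. The two actions of $\mathsf Z$ on them agree up to an automorphism of $\mathsf Z$, which plays no role and which we suppress.

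**(L4)** The module $\mathcal O^{\rm la}(\widetilde X)$ is a sequential colimit of direct summands of orthonormalizable Banach $\mathcal O(X)$-modules. For every affinoid perfectoid $\mathrm{Spa}\,A\to\widetilde X$, the orbit map gives an isomorphism
$$\mathcal O^{\rm la}(\widetilde X)\widehat\otimes_{\mathcal O(X)}A\cong\mathcal C^{\rm an}(K,A)^{\mathfrak u^0}.$$
This is the descent theorem [RC1, Thm. 1.0.3(3)], applied to the kernel of the Sen operator on $\mathcal C^{\rm an}(K,\widehat{\mathcal O})$ as in [RC2, §6.2]. That operator is the action of $\mathfrak u^0$ by [DRC, Thm. 1.4].

### 3.2. Kodaira vanishing

By Gross and Hopkins [GH, §23], the period map sends the polydisc $\{v(u_i)\geq1-i/n\}$ of the Lubin–Tate space isomorphically onto a polydisc in $\mathbb P$. The $n$ translates of the latter by powers of a uniformizer of $D$ cover $\mathbb P$. After rescaling the homogeneous coordinates by powers of $\varpi_L^{1/n}$, these translates become the standard charts $\{|z_a|=\max_b|z_b|\}$ for $0\le a\le d$.

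Let $\mathcal O^+(k)$ be the sheaf generated by $z_a^k$ on the $a$-th chart. For a smooth $\mathbb F_p$-representation $\pi$ of $\mathrm{GL}_n(L)$, and $\eta\in\mathcal O_C$ with $|p|\leq|\eta|<1$, put
$$\mathcal G_\eta(k)=\mathcal F_\pi\otimes_{\mathbb F_p}\mathcal O^+(k)/\eta .$$

**Proposition 3.1.** *The group $H^i_{\text{ét}}(\mathbb P,\mathcal G_\eta(-k))$ is almost zero for $i<d$ and $k\geq1$.*

*Proof.* We work in the almost category.

(a) Let $T=\{|z_0|\le|\eta|\max_b|z_b|\}$. We first show that, for $|\eta|$ close to $1$,
$$H^i(\mathbb P,T;\mathcal G_\eta(-k))=0\qquad(i<d,\ k\geq1).\tag{3.1}$$
Let $\mathbb D$ be the polydisc $|w_b|\le|\eta|^{-1}$, where $w_b=z_b/z_0$. Then $\mathbb P=\mathbb D\cup T$, so we may replace the pair $(\mathbb P,T)$ by $(\mathbb D,\mathbb D\cap T)$.

The period map is étale and partially proper, so its section over the unit polydisc extends to $\mathbb D$ when $|\eta|$ is close to $1$. Over $\mathbb D$ the sheaf $\mathcal F_\pi$ then comes from a representation of $\mathrm{GL}_n(\mathcal O_L)$, and is a filtered union of local systems $\mathbb L$ of finite rank. It suffices to treat one such $\mathbb L$.

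Assume also that $|p|\le|\eta|^3$. Let $\widetilde{\mathbb D}\to\mathbb D$ be the $\mathbb Z_p^d$-torsor of $p$-power roots of the units $x_b=1+\eta^2w_b$. It is a rational subset of the perfectoid torus. By Hochschild–Serre it suffices to prove the vanishing on $\widetilde{\mathbb D}$.

By [Sc1, Lem. 4.12], the relative cohomology there is computed by the relative Čech complex of the standard charts. By the same lemma, this complex is the one for the trivial local system, tensored with an almost projective $\mathcal O^+(\widetilde{\mathbb D})/\eta$-module. So we may assume that $\mathbb L$ is trivial.

The tilt of $\widetilde{\mathbb D}$ is the perfection of the polydisc of radius $|\eta|^{-1}$ with coordinates $w_b^\flat=(x_b^\flat-1)/(\eta^{\flat})^2$. These correspond to the $w_b$ modulo $p/\eta^2$. Hence the charts, the subset $T$, and the transition functions modulo $\eta$ all correspond under tilting. By excision again, we must compute
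$$H^i(\mathbb P^\flat,T^\flat;\mathcal O^+(-k)/\eta^\flat),$$
where $\mathbb P^\flat$ is the perfected projective space over $C^\flat$.

The Čech complexes split according to monomials of total degree $-k<0$. For $\mathbb P^\flat$, only monomials with all exponents negative contribute, and they do so in degree $d$. For $T^\flat$, covered by the charts $1,\dots,d$, the monomials are $(z_0/\eta^\flat)^{a_0}z_1^{a_1}\cdots z_d^{a_d}$ with $a_0\geq0$. Only those with $a_1,\dots,a_d<0$ contribute, in degree $d-1$. The long exact sequence of the pair gives (3.1).

(b) We now prove the proposition by induction on $i<d$, for all $k$ and $\eta$ at once. Let $k>n$. All twists in the exact Koszul complex
$$0\to\mathcal G_\eta(-k)\to\mathcal G_\eta(1-k)^{\oplus n}\to\cdots\to\mathcal G_\eta(n-k)\to0$$
are negative. So the induction hypothesis shows that
$$(z_0,\dots,z_d):H^i(\mathbb P,\mathcal G_\eta(-k))\to H^i(\mathbb P,\mathcal G_\eta(1-k))^{\oplus n}$$
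is injective.

Multiplication by $z_0$ vanishes on $T$. By (3.1) it therefore vanishes on $H^i$ when $|\eta|$ is close to $1$, and the same holds for each $z_a$. Thus $H^i(\mathbb P,\mathcal G_\eta(-k))=0$ for such $\eta$, and then for all $\eta$ by dévissage.

For any $k\geq1$, Frobenius gives $\mathcal G_\eta(-k)\cong\mathcal G_{\eta^{p^m}}(-p^mk)$ whenever $|\eta|^{p^m}\geq|p|$. Taking $p^m>n$ and using dévissage once more finishes the proof. ∎

### 3.3. The action of the enveloping algebra

Let $\mathcal N$ be a sheaf of $\mathcal O_{\mathbb P}$-modules with a compatible action of $\mathfrak{gl}_n$, killed by $\mathfrak n^0$. The Levi bundle $\mathcal End(\mathcal L)\oplus\mathcal End(\mathcal Q)$ acts $\mathcal O$-linearly on $\mathcal N$. So does the centre
$$\mathsf Z'=\mathbb Q[\theta]\otimes Z(\mathfrak{gl}_{n-1})$$
of its enveloping algebra, where $\theta$ is the identity of $\mathcal L$. This action commutes with $\mathfrak{gl}_n$, and $\mathsf Z$ acts through the finite injective Harish-Chandra map $\mathsf Z\to\mathsf Z'$.

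Let $P$ be the characteristic polynomial for $\mathfrak{gl}_{n-1}$. It is monic of degree $n-1$, with coefficients in $Z(\mathfrak{gl}_{n-1})$.

**Lemma 3.2.** *The operator $P(\Xi)$ maps $\mathcal N\otimes V$ into $\mathcal N\otimes\mathcal L$. On $\mathcal N\otimes\mathcal L$ it equals $P(\theta+a)$, for a rational constant $a$.*

*Proof.* Choose a local frame $v'_1,\dots,v'_n$ with $v'_1$ spanning $\mathcal L$, and let $e'_{ij}$ be the corresponding sections of $\mathcal O\otimes\mathfrak{gl}_n$. The tensor $\sum e_{ij}\otimes e_{ji}$ is invariant under conjugation. So for a constant vector $v=\sum f_iv'_i$ we have
$$\Xi(s\otimes v)=\sum_{i,j}f_i\,(e'_{ij}s)\otimes v'_j .$$
For $j>1$ the section $e'_{1j}$ lies in $\mathfrak n^0$ and acts by zero. Modulo $\mathcal L$, only the terms with $i,j>1$ remain. Thus $\Xi$ induces on $\mathcal N\otimes\mathcal Q$ the analogous operator for $\mathcal End(\mathcal Q)$, which is killed by $P$.

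By the Leibniz rule, $\Xi(s\otimes v'_1)=\theta s\otimes v'_1+s\otimes\Xi(v'_1)$. The last term involves the operator $\Xi$ for $\mathcal N=\mathcal O$. Its restriction to $\mathcal L$ is an $\mathcal O$-linear endomorphism defined over $\mathbb Q$, hence a constant $a$. ∎

**Theorem 3.3.** *For every admissible unitary $\Pi$ and every $i<d$, the ideal $J$ kills $S^i(\Pi)^{\rm an}$.*

*Proof.* Fix a finite cover of $\mathbb P$ by small rational subsets $X_a$ of the standard charts, and a compact open subgroup $H\subset D^\times$ stabilizing the $\widetilde X_a$. For an equivariant vector bundle $\mathcal E$, let $\mathcal C(\mathcal E)$ be the Čech complex of $\mathcal F_\Pi\widehat\otimes\widehat{\mathcal O}\otimes\mathcal E$ for the cover $\bigsqcup\widetilde X_a\to\mathbb P$.

Its terms are finite sums of spaces $\mathcal E(X)\otimes\widehat{\mathcal O}(\widetilde X)\widehat\otimes W$, with $X$ small and $W$ a Banach space on which $H$ acts trivially. By (L3) and Lemma 2.5, these terms have no higher locally analytic vectors, and $\mathfrak n^0$ kills $\mathcal C(\mathcal O)^{\rm an}$.

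By (L1), $\mathcal C(\mathcal O)$ is a strict complex with cohomology $S^i(\Pi)\widehat\otimes C$. This has no higher locally analytic vectors, by admissibility. Hence
$$H^i(\mathcal C(\mathcal O)^{\rm an})=S^i(\Pi)^{\rm an}\widehat\otimes C.\tag{3.2}$$
By Proposition 3.1 and $p$-adic completeness, $\mathcal C(\mathcal L)$ is exact in degrees $<d$. Hence so is $\mathcal C(\mathcal L)^{\rm an}$.

By Lemma 3.2, the endomorphism $P(\Xi)$ of $\mathcal C(\mathcal O)^{\rm an}\otimes V$ factors through $\mathcal C(\mathcal L)^{\rm an}$. It therefore vanishes on $H^i$ for $i<d$, and Lemma 2.1 applies. ∎

**Corollary 3.4.** *Let $t=(t_1,\dots,t_s)$ be endomorphisms of $\Pi$, and write $[t]$ for their common kernel. The map $S^d(\Pi[t])^{\rm an}\to S^d(\Pi)^{\rm an}[t]$ has degenerate kernel and cokernel.*

*Proof.* Let $Q_1$ and $Q_2$ be the image and cokernel of $t:\Pi\to\Pi^{\oplus s}$. By the long exact sequences, the kernel is a quotient of $S^{d-1}(Q_1)^{\rm an}$ and the cokernel is a subquotient of $S^{d-1}(Q_2)^{\rm an}$. ∎

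## 4. Non-vanishing in the middle degree

Here we prove part (2) of Theorem 1.2.

### 4.1. From Drinfeld's space to the flag variety

We write $C_\bullet$ for the Chevalley–Eilenberg chain complex.

**Proposition 4.1.** *Let $Y$ be a bounded ind-Banach complex over $C$, in degrees $\geq0$, with compatible continuous actions of $\mathfrak{gl}_n$ on its Banach steps. Suppose that $c\in\mathsf Z$ kills the cohomology of $C_\bullet(\mathfrak u^0,\mathcal O(X)\widehat\otimes Y)$ for every toric affinoid $X$ and every map $X\to\Omega$. Then a power of $c$ kills $H^0(Y)$.*

*Proof.* Let $\mathcal B$ be the Berkovich space of full flags $V_1\subset\dots\subset V_n=V$, and let $\mathfrak n_{\mathcal B}\cong\Omega^1_{\mathcal B}$ be the bundle of nilradicals. Put
$$\mathcal K=C_\bullet(\mathfrak n_{\mathcal B},\mathcal O_{\mathcal B}\widehat\otimes Y).$$
The terms of $\mathcal K$ are acyclic on affinoids. Every point has a countable basis of toric affinoid neighbourhoods, so the stalks of $\mathcal K$ are ind-Banach complexes.

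In this proof, a complex is called *null* if its cohomology is killed by a power of $c$ whose exponent does not depend on the points under consideration. Let $\mathcal B^{(k)}$ be the set of flags for which $V_k$ lies in no $L$-rational hyperplane. We show by induction on $k$ that the stalks of $\mathcal K$ on $\mathcal B^{(k)}$ are null. For $k=1$ this follows from the hypothesis, using the Hochschild–Serre filtration for the ideal $\mathfrak u^0\subset\mathfrak n_{\mathcal B}$.

Let $k\geq2$, let $q$ be the projection forgetting $V_{k-1}$, and let $y\in q(\mathcal B^{(k)})$. The fibre $q^{-1}(y)$ is a projective line over the completed residue field of $y$. Let $\Sigma$ be its subset of points outside $\mathcal B^{(k-1)}$. These are the points where $V_{k-1}$ is the intersection of $V_k$ with an $L$-rational hyperplane containing $V_{k-2}$. Such hyperplanes form a compact set. Hence $\Sigma$ is a profinite set of rational points of the fibre, and each of them lies on a local section of $q$. We must show that $\mathcal K_s$ is null for $s\in\Sigma$.

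Choose a frame adapted to the partial flag near $y$. Over small neighbourhoods $T$ of $y$, it identifies $q^{-1}(T)$ with $T\times\mathbb P^1$. It also makes a standard parabolic subalgebra, with nilradical $\mathfrak v$, act on $\mathcal O(T)\widehat\otimes Y$. The factor $\mathfrak{sl}_2$ of its Levi acts on
$$Y'=\varinjlim_TC_\bullet(\mathfrak v,\mathcal O(T)\widehat\otimes Y),$$
and acts diagonally on $\mathcal K|_{q^{-1}(y)}$. We arrange that $\infty\notin\Sigma$, and take a nonzero nilpotent $e\in\mathfrak{sl}_2$ fixing $\infty$. We write $N/e$ for the cone of $e$ on a complex $N$.

(a) The complex $Y'/e$ is the restriction of $\mathcal K$ to the section $\infty$. It is therefore quasi-isomorphic to the cone, on the stalk $\mathcal K_\infty$, of a local equation of that section. So it is null by the induction hypothesis.

(b) We have $\mathfrak n_{\mathcal B}/\mathfrak v=\Omega^1_{\mathbb P^1}$. The groups $H^0(\mathbb P^1,\mathcal O)$ and $H^1(\mathbb P^1,\Omega^1)$ are trivial one-dimensional representations of $\mathfrak{sl}_2$. So there is an equivariant exact triangle
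$$Y'\to R\Gamma(q^{-1}(y),\mathcal K)\to Y'.$$
By (a), $R\Gamma(q^{-1}(y),\mathcal K/e)$ is null. The stalks of $\mathcal K/e$ outside $\Sigma$ are null, so $R\Gamma(\Sigma,\mathcal K/e)$ is null. As $\Sigma$ is profinite, $\mathcal K_s/e$ is a colimit of direct summands of this complex. Hence it is null for every $s\in\Sigma$.

(c) Take a fibre coordinate $z$ with $e(z)=1$, vanishing on a section through $s$, and trivialize $\mathfrak n_{\mathcal B}$ by translation. Let $\mathcal K^0$ be the restriction of $\mathcal K_s$ to $z=0$. As a graded space, $\mathcal K_s$ is the space $\mathcal K^0\{z\}$ of germs of power series with coefficients in $\mathcal K^0$. On it $e=\partial_z+e_0$, where $e_0$ is bounded on each Banach step.

Thus $\exp(ze_0)$ is an automorphism of $\mathcal K^0\{z\}$, and it conjugates $e$ into $\partial_z$. The conjugated differential is linear in $z$ and commutes with $\partial_z$, so it is constant. Therefore $\mathcal K_s\cong\mathcal K^0\{z\}$ as complexes, and $\mathcal K_s/e\simeq\mathcal K^0[1]$. By (b) and Lemma 2.5, $\mathcal K_s$ is null. This completes the induction.

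Since $\mathcal B^{(n)}=\mathcal B$, the complex $R\Gamma(\mathcal B,\mathcal K)$ is null. As $H^i(\mathcal B,\Omega^j)=0$ for $i\neq j$, it has a finite filtration with graded pieces $H^j(\mathcal B,\Omega^j)\otimes Y$, whose first step is $Y$. All these pieces lie in degrees $\geq0$, so $H^0(Y)$ embeds in $H^0(\mathcal B,\mathcal K)$. ∎

### 4.2. Cofree representations

Call an admissible unitary $\Pi$ *cofree* if it is a direct summand of some $\mathcal C(K,E)^{\oplus r}$ for one compact open subgroup $K$, equivalently for all. For cofree $\Pi$ and small $X$, put
$$\mathcal N(X)=(\Pi\widehat\otimes\mathcal O^{\rm la}(\widetilde X))^K=(\Pi^{\rm an}\widehat\otimes\widehat{\mathcal O}(\widetilde X))^K.$$
This is a direct summand of $\mathcal O^{\rm la}(\widetilde X)^{\oplus r}$. By (L3) it defines a sheaf on $\mathbb P$ which is acyclic on small affinoids and killed by $\mathfrak n^0$. As in (3.2),
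$$H^i(\mathbb P,\mathcal N)=S^i(\Pi)^{\rm an}\widehat\otimes C.\tag{4.1}$$
The topological space of $\mathbb P$ has cohomological dimension $d$, so $S^i(\Pi)=0$ for $i>d$.

**Lemma 4.2.** *Let $A$ be as in (L4). Then $H^j(\mathfrak u^0,\mathcal C^{\rm an}(K,A))=0$ for $j>0$. Every nonzero $c\in\mathsf Z$ is surjective on $\mathcal C^{\rm an}(K,E)$ and on $\mathcal C^{\rm an}(K,A)^{\mathfrak u^0}$.*

*Proof.* The statements are local on $K$, so by translation they concern germs at $1$. Conjugation by a suitable element of $\mathrm{GL}_n(A)$ is an automorphism of the space of germs which commutes with $\mathsf Z$ and turns $\mathfrak u^0$ into the Lie algebra of a constant unipotent subgroup. The first statement is then the Poincaré lemma.

On the group, and on its quotient by that subgroup, $c$ is a nonzero invariant differential operator. Its principal symbol is therefore nonzero at the base point, and the Cauchy–Kovalevskaya recursion solves $cu=f$ formally. Derivations are bounded on Tate algebras, so the normal derivatives of $u$ grow at most geometrically. Hence $u$ converges near the base point. ∎

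**Proposition 4.3.** *If $\Pi$ is cofree, every nonzero $c\in\mathsf Z$ is surjective on $S^d(\Pi)^{\rm an}$.*

*Proof.* By (L4) and Lemma 2.6, $\mathcal N(X)$ is a $\mathsf Z$-equivariant direct summand of $(\Pi^{\rm an}\widehat\otimes A)^{\mathfrak u^0}$ for suitable $A$. By Lemma 4.2, $c$ is surjective on the sheaf $\mathcal N$. It is therefore surjective on its top cohomology, and we conclude by (4.1). ∎

**Theorem 4.4.** *Let $\Pi$ be cofree, and let $t=(t_1,\dots,t_s)$ be commuting endomorphisms with $\Pi[t]\neq0$. Then $S^d(\Pi)^{\rm an}[t]$ is not degenerate.*

*Proof.* Let $B$ be the polynomial ring $\mathsf Z[t_1,\dots,t_s]$. Let $\mathfrak a$ be an associated prime of the nonzero $B$-module $\Pi[t]^{\rm an}$. It has the form $(\mathfrak q,t)$ with $\mathfrak q$ a prime of $\mathsf Z$.

For a complex $N$ of $B$-modules, put $\Gamma N=R\Gamma_{\mathfrak a}(N)_{\mathfrak a}$, computed as a colimit of Koszul complexes. Since $B$ is countable, $\Gamma$ preserves ind-Banach complexes and commutes with $\widehat\otimes W$. Call $N$ *negligible* if a nonzero element of $\mathsf Z$ kills the cohomology of $\Gamma N$. This property is stable under cones and direct summands. By Lemma 2.5 it is stable under $\widehat\otimes W$, with the same element of $\mathsf Z$.

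The module $H^0(\Gamma\Pi^{\rm an})$ is nonzero by the choice of $\mathfrak a$. Every nonzero $c\in\mathsf Z$ is surjective on $\Pi^{\rm an}$ by Lemma 4.2. Applying Lemma 2.3 to $\Pi^{\rm an}[c]$, we see that $c$ is also surjective on $H^0(\Gamma\Pi^{\rm an})$. Hence
$$\text{no nonzero element of }\mathsf Z\text{ kills }H^0(\Gamma\Pi^{\rm an}).\tag{4.2}$$
We assume that $S^d(\Pi)^{\rm an}[t]$ is degenerate and contradict (4.2).

(a) *The complex $R\Gamma(\mathbb P,\mathcal N)$ is negligible.* By (4.1) it suffices to treat each $S^i(\Pi)^{\rm an}$. For $i<d$ it is killed by $c_0$, by Theorem 3.3. For $i=d$, Lemma 2.3 leaves only $H^0_{\mathfrak a}(S^d(\Pi)^{\rm an})_{\mathfrak q}$. By dévissage from our assumption, each vector of this module is killed by a power of $J$ and a power of $\mathfrak q$. So Lemma 2.2 applies.

(b) *The complex $R\Gamma(\mathbb P,\mathcal N\otimes\mathcal L^k)$ is negligible for all $k\geq0$,* where $B$ acts through $\mathcal N$. Apply Lemma 3.2 to $\mathcal N\otimes\mathcal L^k$. It shows that an element $P(\theta+a_k)$ of $\mathsf Z'$, with $a_k\in\mathbb Q$, acts on $\mathcal N\otimes\mathcal L^{k+1}$ by a map factoring through $\mathcal N\otimes\mathcal L^k\otimes V$. This element is nonzero, and the domain $\mathsf Z'$ is finite over $\mathsf Z$, so it divides a nonzero element of $\mathsf Z$. Now use induction on $k$.

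(c) Let $X\to\Omega$ be a map from a toric affinoid. Let $\mathrm{Spa}\,A$ be the fibre product over $\Omega$ of $X_\infty$ with one of the $\mathcal O_D^\times$-torsors that make up $\mathcal M$, and let $y:\mathrm{Spa}\,A\to\mathbb P$ be the resulting map. The graph of $y$ is resolved by the Koszul complex with terms $\mathcal L^j\boxtimes\wedge^jy^*\mathcal Q^\vee$ for $0\leq j\leq d$.

Tensor this complex with $\mathcal N$, and take the Čech complex of our finite cover of $\mathbb P$. The result is filtered by shifts of the complexes
$$R\Gamma(\mathbb P,\mathcal N\otimes\mathcal L^j)\widehat\otimes\wedge^jy^*\mathcal Q^\vee .$$
By (b) it is negligible, with an element $c\in\mathsf Z$ that does not depend on $X$.

We compute this complex in another way. Let $X_I$ be an intersection of members of the cover. Since $\mathcal L$ is trivial on the Lubin–Tate disc, $y^{-1}(X_I)$ is a rational subset $\mathrm{Spa}\,A_I$ of $\mathrm{Spa}\,A$. The Koszul complex over $\mathcal O(X_I)\widehat\otimes A$ is a strict resolution of $A_I$. By (L4), after tensoring with $\mathcal N(X_I)$ it resolves
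$$\mathcal N(X_I)\widehat\otimes_{\mathcal O(X_I)}A_I=(\Pi^{\rm an}\widehat\otimes A_I)^{\mathfrak u^0}.$$
By Lemma 4.2 this is quasi-isomorphic, up to shift, to $C_\bullet(\mathfrak u^0,\Pi^{\rm an}\widehat\otimes A_I)$. By Tate acyclicity on $\mathrm{Spa}\,A$, the total complex is thus a shift of $C_\bullet(\mathfrak u^0,\Pi^{\rm an}\widehat\otimes A)$. By Lemma 2.6 it has $C_\bullet(\mathfrak u^0,\Pi^{\rm an}\widehat\otimes\mathcal O(X))$ as a direct summand.

(d) By (c), Proposition 4.1 applies to $c$ and $Y=\Gamma(\Pi^{\rm an}\widehat\otimes C)$. So a power of $c$ kills $H^0(\Gamma\Pi^{\rm an})$, which contradicts (4.2). ∎

## 5. Local-global compatibility

We now identify the Galois action on $S^d(\widehat S)$ and deduce Theorem 1.1.

### 5.1. Global setup

Write $U^\wp=U^pU^\wp_p$. The space $\widehat S$ consists of the continuous functions $f:G(F^+)\backslash G(\mathbb A^\infty_{F^+})/U^p\to W^\wp$ such that $f(gu)=u^{-1}f(g)$ for $u\in U_p^\wp$. Small compact open subgroups of $\mathrm{GL}_n(L)$ act freely, with finitely many orbits, on $G(F^+)\backslash G(\mathbb A^\infty_{F^+})/U^\wp$. So $\widehat S$ is cofree.

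The spherical Hecke operators at the split places prime to $p$ and to the level generate a profinite algebra $\mathbb T$ acting on $\widehat S$ (see [BD, §6]). The ideal $\mathfrak m_\rho$ is defined by equating the Hecke polynomials with the characteristic polynomials of Frobenius on $\rho$. The Galois representations of classical forms [Gu] glue to a continuous $n$-dimensional determinant $\mathsf D:\mathbb T[\mathrm{Gal}_F]\to\mathbb T$ in the sense of [Ch].

Let $G'$ be the inner form of $G$ which is $D^\times$ at $\wp$, has signature $(n-1,1)$ at one real place, and is unchanged elsewhere. Its Shimura varieties $\mathrm{Sh}_{HU^\wp}$, for $H\subset D^\times$ compact open, are projective of dimension $d$ over $F$. Let $\widetilde H^i=\widetilde H^i(W^\wp)$ be their cohomology with coefficients in $W^\wp$, completed with respect to $H$. We use three results.

**(G1)** (Varshavsky [Va, Main Theorem], restricted to a fibre of the similitude factor.) There is an isomorphism, compatible with Hecke operators and Weil descent data,
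$$\varprojlim_H\mathrm{Sh}_{HU^\wp,C}\cong\big(\mathcal M\times G(F^+)\backslash G(\mathbb A^\infty_{F^+})/U^\wp\big)/\mathrm{GL}_n(L).$$
The right side maps to $\mathbb P$ with profinite fibres. Taking direct images, as in [Sc2, §6], gives an isomorphism $S^i(\widehat S)\cong\widetilde H^i$ which is equivariant for $\mathbb T$, $D^\times$ and $\mathrm{Gal}_L$.

**(G2)** (The Eichler–Shimura relation: [We] for PEL data, [DHKZ] for data of abelian type.) At almost all split places, Frobenius is a root of the Hecke polynomial on the cohomology of $\mathrm{Sh}_{HU^\wp}$ with algebraic coefficients. These local systems are pulled back from the Igusa stack, so the argument of [DHKZ] covers them.

Depending on sign conventions, this is the polynomial attached to $\mathsf D$ or to its dual twisted by $\varepsilon^{1-n}$, with $\varepsilon$ the cyclotomic character. The choice does not depend on the global data and does not affect the argument, so we assume the former.

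**(G3)** ([HL], [Ba], [Ca].) Let $\pi'$ be a cohomological automorphic representation of $G'$ whose highest weight is regular at one real place, and such that $\pi'_\wp$ is an unramified character. Its base change to $\mathrm{GL}_n(\mathbb A_F)$ is cuspidal and is a twist of Steinberg at $\tilde\wp$. Its Galois representation has the Hodge–Tate weights prescribed by the weight of $\pi'$, and has $N^{n-1}\neq0$ at $\tilde\wp$.

### 5.2. The Galois action on completed cohomology

The Eichler–Shimura relation alone need not force a representation to be a sum of copies of $\rho$. It does so when the image is large, by an argument in the style of Nekovář [Ne]. We reduce to that case by density.

**Lemma 5.1.** *Let $r:\mathrm{Gal}_F\to\mathrm{GL}_n(\overline E)$ have Zariski dense image. Let $N$ be a finite-dimensional representation on which every $g$ is a root of the characteristic polynomial of $r(g)$. Then $N$ is a direct sum of copies of $r$.*

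*Proof.* The relation extends to the Zariski closure $\mathcal G$ of the image in $\mathrm{GL}_n\times\mathrm{GL}(N)$. It shows that the kernel $R$ of $\mathcal G\to\mathrm{GL}_n$ is unipotent, so $\mathcal G=\mathrm{GL}_n\ltimes R$. It also shows that the weights of $N$ are weights of $V$, so $N|_{\mathrm{GL}_n}\cong V^{\oplus m}$.

Hence $\mathrm{Lie}\,R\subset\mathrm{End}(N)$ is a sum of trivial and adjoint representations. If $R\ne1$, it contains some $u\neq1$ commuting with the diagonal torus. For $x$ regular diagonal, $xu$ is then not semisimple on $N$, although it is killed by a separable polynomial. So $R=1$. ∎

**Proposition 5.2.** *The Cayley–Hamilton ideal $I\subset\mathbb T[\mathrm{Gal}_F]$ of $\mathsf D$ kills $\widetilde H^d$.*

*Proof.* Put $H_0=\mathcal O_D^\times$.

(a) *The $H_0$-algebraic vectors are dense in $(\widetilde H^d)^{\rm an}$.* Let $\Lambda$ be the Iwasawa algebra over $E$ of a small uniform subgroup $H$, and let $M_j(W^\wp)$ be the dual of $\widetilde H^j(W^\wp)$. Poincaré duality [CE] gives a spectral sequence
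$$\mathrm{Ext}^i_\Lambda\big(M_j((W^\wp)^\vee),\Lambda\big)\Rightarrow M_{2d-i-j}(W^\wp).$$
The kernel of the edge map $M_d(W^\wp)\to\mathrm{Hom}_\Lambda(M_d((W^\wp)^\vee),\Lambda)$ is filtered by subquotients of the terms with $j<d$.

After the faithfully flat base change to $D(H)$, this kernel is $\mathsf Z$-torsion by Theorem 3.3. But $D(H)\otimes_\Lambda M_d(W^\wp)$ has no $\mathsf Z$-torsion, by Proposition 4.3. So the kernel is zero, and $M_d(W^\wp)$ embeds in a finite free $\Lambda$-module.

Thus $(\widetilde H^d)^{\rm an}$ is a quotient of a finite sum of copies of $\mathcal C^{\rm an}(H_0,E)$. Polynomial functions are dense in the latter, which proves (a).

(b) Let $V_\lambda$ be an irreducible algebraic representation of $\mathrm{Res}_{L/\mathbb Q_p}D^\times$ on which $c_0$ acts nontrivially. By Theorem 3.3, $\mathrm{Ext}^j_{H_0}(V_\lambda,(\widetilde H^i)^{\rm an})=0$ for $i<d$. Emerton's spectral sequence [Em] therefore gives
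$$N_\lambda:=\mathrm{Hom}_{H_0}(V_\lambda,\widetilde H^d)=H^d(\mathrm{Sh}_{H_0U^\wp},V_\lambda^\vee\otimes W^\wp).$$
By Matsushima's formula, $N_\lambda\otimes\overline E$ is a direct sum of $\mathbb T$-eigenspaces. When $\lambda$ is regular at the embedding $L\subseteq E$, they come from automorphic representations as in (G3).

Let $r$ be the Galois representation of one of these eigenspaces. It is semisimple, and its restriction to any open subgroup is indecomposable because $N^{n-1}\neq0$. So the identity component of its Zariski closure acts irreducibly.

There are finitely many conjugacy classes of proper connected semisimple subgroups of $\mathrm{SL}_n$, and each has rank less than $n-1$. The Hodge–Tate cocharacter of $r$ at $L\subseteq E$ is conjugate into the Zariski closure. Hence $r$ has Zariski dense image in $\mathrm{GL}_n$, provided the component of $\lambda$ at that embedding avoids a fixed finite set of rational affine hyperplanes. By (G2), Chebotarev's theorem and Lemma 5.1, the eigenspace is then a sum of copies of $r$. So it is killed by $I$.

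(c) Choose a nonzero multiple $f\in\mathsf Z$ of $c_0$ which kills all the $V_\lambda$ excluded in (b). Then $I$ kills $fv$ for every $H_0$-algebraic vector $v$. By (a) and Proposition 4.3, the vectors $fv$ are dense in $(\widetilde H^d)^{\rm an}$, hence in $\widetilde H^d$. ∎

### 5.3. The main result

**Theorem 5.3.** *Let $\rho$ be absolutely irreducible with $\Pi(\rho)\neq0$. Then $\widetilde H^d[\mathfrak m_\rho]\cong\rho\otimes\tau$ for an admissible Banach representation $\tau$ of $D^\times$, and $\tau^{\rm an}$ is not degenerate. The natural $D^\times\times\mathrm{Gal}_L$-equivariant map*
$$S^d(\Pi(\rho))^{\rm an}\longrightarrow\rho_{\tilde\wp}\otimes\tau^{\rm an}$$
*has degenerate kernel and cokernel.*

*Proof.* The algebra $\mathbb T$ acts on $\Pi(\rho)$ and on $\widetilde H^d[\mathfrak m_\rho]$ through a character which sends $\mathsf D$ to $\det\rho$. By Proposition 5.2, $E[\mathrm{Gal}_F]$ acts on $\widetilde H^d[\mathfrak m_\rho]$ through the Cayley–Hamilton quotient for $\det\rho$. This quotient is $M_n(E)$ by [Ch, Thm. 2.22], which gives the factorization.

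Admissible Banach representations satisfy the descending chain condition. So there are $t_1,\dots,t_s\in\mathfrak m_\rho$ with $\widehat S[t]=\Pi(\rho)$ and $\widetilde H^d[t]=\widetilde H^d[\mathfrak m_\rho]$. The remaining assertions follow from (G1), Theorem 4.4 and Corollary 3.4. ∎

**Corollary 5.4.** *Theorem 1.1 holds.*

*Proof.* Let $\tau$ and $\tau'$ be attached to $\rho$ and $\rho'$ by Theorem 5.3, and let $\ell$ be given by Lemma 2.4 for $\tau^{\rm an}$. Put $\mathbb V=S^d(\Pi(\rho))^{\rm an}$ and $\mathbb V'=S^d(\Pi(\rho'))^{\rm an}$. By (L2), $\mathbb V^{\oplus a}\cong\mathbb V'^{\oplus b}$ as representations of $D^\times\times\mathrm{Gal}_L$.

Let $\sigma$ be a finite-dimensional continuous representation of $\mathrm{Gal}_L$. As $\mathrm{Gal}_L$ is topologically finitely generated, $\mathrm{Hom}_{\mathrm{Gal}_L}(\sigma,-)$ is computed by a finite limit. It therefore preserves maps with degenerate kernel and cokernel. Theorem 5.3 gives
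$$\ell(\mathbb V)=n\,\ell(\tau^{\rm an}),\qquad \ell\big(\mathrm{Hom}_{\mathrm{Gal}_L}(\sigma,\mathbb V)\big)=\ell(\tau^{\rm an})\,\dim_E\mathrm{Hom}_{\mathrm{Gal}_L}(\sigma,\rho),$$
and likewise for $\mathbb V'$.

The first equality shows that $a\,\ell(\tau^{\rm an})=b\,\ell(\tau'^{\rm an})$, and this number is finite and nonzero. The second then gives
$$\dim_E\mathrm{Hom}_{\mathrm{Gal}_L}(\sigma,\rho)=\dim_E\mathrm{Hom}_{\mathrm{Gal}_L}(\sigma,\rho')\quad\text{for all }\sigma .$$
By a theorem of Auslander [Au], a finite-dimensional module over a finite-dimensional algebra is determined by the dimensions of the spaces of homomorphisms into it. Applying this to the image of $E[\mathrm{Gal}_L]$ in $\mathrm{End}_E(\rho\oplus\rho')$, we obtain $\rho|_{\mathrm{Gal}_L}\cong\rho'|_{\mathrm{Gal}_L}$. ∎
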